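\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Bp}{\mathbf{B}_+}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{Examp}[Thm]{Example}

\begin{document}
\title{Dual Graphs of Semi-Stable Degenerations of\\ Toric and Rationally Connected Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dual graphs of projective semi-stable degenerations of toric varieties up to PL homeomorphism: they are exactly the collapsible polyhedra. Each of them occurs for every smooth projective variety of large dimension. For rationally connected varieties we determine the dual graphs up to isomorphism: they are exactly the collapsible simplicial complexes. Some of these complexes come neither from a partition of a polytope nor from any semi-stable degeneration of projective space.
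\end{abstract}

\section{Introduction}

A semi-stable degeneration breaks a smooth variety into smooth pieces that meet transversely. Its first invariant is the pattern in which the pieces meet. This paper is about the patterns that are possible. We work over $\C$, with the following conventions.

\begin{Def}
A \emph{semi-stable degeneration} is a projective morphism with connected fibers from a smooth variety to a smooth curve $C\ni0$, which is smooth over $C\setminus\{0\}$ and whose fiber $\sum_{i\in I}D_i$ over $0$ is a reduced simple normal crossing divisor. We require the intersections $D_\tau=\bigcap_{i\in\tau}D_i$ to be connected. The \emph{dual graph} is the simplicial complex $\{\tau\subset I : D_\tau\ne\emptyset\}$.
\end{Def}

The main theorem of Hu \cite[Theorem 4.1]{hu} starts from a non-singular semi-stable partition $\Gamma$ of a non-singular polytope. It produces a semi-stable degeneration of the corresponding toric variety whose dual graph is the nerve $K_\Gamma$ of the partition. The partition has to be supplied, and the theorem does not say which complexes can be reached. In the other direction, de Fernex, Koll\'ar and Xu \cite[Theorem 4]{dfkx} proved that the dual graph is contractible whenever the general fiber is rationally connected. They noted that they had no example in which it is not collapsible.

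Our first result replaces the hypothesis that a partition is given by a condition on the dual graph alone, and this condition is necessary.

\medskip\noindent
{\bf Theorem \ref{toric}} \emph{A compact polyhedron is PL homeomorphic to the dual graph of a semi-stable degeneration of a toric variety if and only if it is collapsible. In that case it comes from a non-singular semi-stable partition of a simplex, and it occurs for every smooth projective variety of sufficiently large dimension.}

\medskip
One would like to prescribe the triangulation too. Theorem \ref{limit} and Example \ref{six} show that partitions of polytopes cannot do this, and that arbitrary semi-stable degenerations of $\CP^n$ cannot do it either. Our principal result is a construction that does, at the price of allowing the general fiber to be rationally connected instead of toric.

\medskip\noindent
{\bf Theorem \ref{exact}} \emph{A finite simplicial complex is isomorphic to the dual graph of a semi-stable degeneration with rationally connected general fiber if and only if it is collapsible.}

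\medskip
The idea of the proof is to reverse one elementary collapse at a time by a flip. The variety at hand usually contains nothing that can be flipped, so we first pass to a tower of projective bundles over it. The flip there would have quotient singularities. We remove them by cutting with a family of Fano complete intersections. This makes one component of the central fiber singular, in such a way that the flip makes it smooth again. The induction continues because a large part of the new variety still has toric coordinates.

Section 2 collects the results that we quote. Section 3 is combinatorial, and constructs the partitions. Section 4 proves that the dual graphs are collapsible and treats toric varieties. Section 5 proves Theorem \ref{exact}, and Section 6 lists what is left open.

Several earlier works are close to ours. Koll\'ar \cite{kollar} realized every simplicial complex by a simple normal crossing divisor, and every $\Q$-acyclic one by a rational singularity; there the divisor is not required to be a fiber. Loginov \cite{loginov} showed that semi-stable Fano families have a simplex as dual graph. The nerve of a convex cover of a convex set, such as $K_\Gamma$, is collapsible by Chen, Frick and Shiu \cite{cfs}, and Jeffs and Novik \cite{jn} found collapsible complexes that are not such nerves. Collapsibility for degenerations of rational surfaces is known, see \cite{soukhanov}. Our proof of collapsibility in general is a short addition to the arguments of \cite{dfkx}. The main new work is in the constructions.

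\section{Brief review of collapses and dual graphs}

Suppose that the only face of a simplicial complex strictly containing $\sigma\neq\emptyset$ is $\sigma\cup\{v\}$. Removing these two faces is an \emph{elementary collapse}. A finite complex is \emph{collapsible} if elementary collapses reduce it to a point. These can be ordered by non-increasing dimension, so a collapsible complex collapses to a spanning tree by steps with $|\sigma|\ge2$. A polyhedron is collapsible if one of its triangulations is.

Let $X$ be a normal $\Q$-factorial variety, projective with connected fibers over $C$, with reduced fiber $D=\sum D_i$ over $0$. We call $(X,D)$ \emph{admissible} if it is log canonical, every non-empty $D_\tau$ is irreducible of codimension $|\tau|$, and these strata are its log canonical centers. So $(X,D)$ is a qdlt pair in the sense of \cite[Definition 35]{dfkx} whose dual graph $K$ is simplicial. The variety $X$ is klt, and $K_X+D\equiv K_X$ over $C$.

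\begin{Prop}\label{mmp}
Let $(X,D)$ be admissible and let $R$ be a $K_X$-negative extremal ray over $C$. The result of the flip, divisorial contraction or Fano contraction of $R$ is admissible. Let $K^+$ be its dual graph.
\begin{enumerate}
\item If $D_v\cdot R>0$, then the step is birational, and $K$ collapses to $K^+$ by removing pairs of the form $(\tau,\tau\cup\{v\})$.
\item If $D_i\cdot R=0$ for all $i$, then $K^+=K$.
\end{enumerate}
\end{Prop}

One of the two cases holds because $D\cdot R=0$. Part 1 is \cite[Theorem 19]{dfkx} and its proof, which apply to qdlt pairs as stated in that paper. Fano contractions are treated in \cite[Proposition 5.5]{hx} and \cite[Proposition 40]{dfkx}. For a birational contraction $g$ in part 2, each $D_i$ is the pullback of a $\Q$-Cartier divisor. Then $D_\tau$ is the full preimage of a set of codimension at most $|\tau|$, so $g$ is an isomorphism at its generic point and no face is lost.

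We also need a description of collapsible polyhedra. Consider a partial order on $\{1,\dots,r\}$, with $e'\prec e$ only if $e'<e$, in which some pairs are declared \emph{inconsistent}. Form a cube complex as follows. Its vertices are the order ideals containing no inconsistent pair. Its cubes are the intervals $[S,S']$, where $S'$ is a vertex and $S'\setminus S$ consists of maximal elements of $S'$. The chains $S_0\subset\dots\subset S_k$ that lie in a cube form the \emph{chain triangulation}.

\begin{Prop}\label{cube}
Every collapsible polyhedron is PL homeomorphic to a cube complex of this form. Every tree is isomorphic to one.
\end{Prop}

Indeed, a collapsible polyhedron is PL homeomorphic to a finite median, or equivalently CAT(0), cube complex \cite{vdv} (see also \cite{af}), and every finite CAT(0) cube complex has the above form \cite{aos}.

\section{Semi-stable partitions of simplices}

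Let $K$ be the chain triangulation of a cube complex as above. Let $A$ be a finite set with a surjection $a\mapsto S_a$ onto the vertices, and put
\[
\triangle=\Big\{\mu\in\R_{\ge0}^A : \sum\mu_a=1\Big\}.
\]
We assign vertices to $\mu$ by a weighted vote, a variant of the majority rule for median graphs. Choose rational numbers $0<\epsilon<1/(4|A|)$ and $\delta>0$ such that $\kappa=\delta r^2<\epsilon^r/2$. For $1\le e\le r$ and $S\subset\{1,\dots,r\}$ set
\[
m_e=\sum_{a:\,e\notin S_a}\mu_a,\qquad g_e=\epsilon^e-m_e,\qquad f_S=\sum_{e\in S}g_e+\delta|S|^2 .
\]
Let $\widetilde\triangle\subset\triangle\times\R$ be defined by $y\ge f_S(\mu)$ for all vertices $S$. Let $\triangle_S\subset\triangle$ be the set where $f_S$ is largest among these functions.

\begin{Thm}\label{partition}
After a dilation, $\widetilde\triangle$ is a non-singular lattice polyhedron, and the $\triangle_S$ form a non-singular semi-stable partition $\Gamma$ with $K_\Gamma=K$. Moreover:
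\begin{enumerate}
\item For each $\mu$ there is an $a_0$ with $\mu_{a_0}>0$ such that $S\subset S_{a_0}$ whenever $\mu\in\triangle_S$.
\item If $A'\subset A$ maps onto the vertices, then each non-empty intersection of the $\triangle_S$ contains a point supported on $A'$.
\end{enumerate}
\end{Thm}

\begin{proof}
Fix $\mu$, and put $S^-=\{e:g_e>\kappa\}$ and $S^+=\{e:g_e\ge-\kappa\}$. For $e\in S^+$ we have $m_e\le2\epsilon^e$. If $e'\prec e$, then $m_{e'}\le m_e$, so $e'\in S^-$. Choose $a_0$ with $\mu_{a_0}\ge1/|A|>2\epsilon$. Then $S^+\subset S_{a_0}$, so $S^+$ contains no inconsistent pair. Thus $[S^-,S^+]$ is a cube.

Adding or removing one element changes $\delta|S|^2$ by at most $\kappa$. Hence every set that maximizes $f_S(\mu)$ among \emph{all} subsets lies in this cube, and is a vertex. This proves 1. For incomparable $S,S'$ we have $f_{S\cup S'}+f_{S\cap S'}>f_S+f_{S'}$. So the maximizers form a chain $S_0\subset\dots\subset S_k$, which is a face of $K$.

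Conversely, take a cube $[S,S']$ and an ordering $e_1,\dots,e_k$ of $S'\setminus S$. A suitable product measure on the vertices of the cube, lifted to $A'$, gives a point $\mu$ with $g_{e_i}=-\delta(2|S|+2i-1)$ for all $i$. At this point $[S^-,S^+]=[S,S']$, and the maximizers are the sets $S\cup\{e_1,\dots,e_i\}$, $0\le i\le k$. So the nerve of the $\triangle_S$ is $K$, and 2 holds.

Return to an arbitrary $\mu$. For $e\in S^+\setminus S^-$ we have $m_e\ge\epsilon^e/2$. Choose $a_e$ with $e\notin S_{a_e}$ and $\mu_{a_e}\ge\epsilon^e/(2|A|)>2\epsilon^{e+1}$. Then $S_{a_e}$ contains every $e'\in S^+$ with $e'>e$. The values of the forms $m_{e'}$, $e'\in S^+\setminus S^-$, on the lattice vectors $[a_e]-[a_0]$ therefore make up a unitriangular matrix. These vectors are parallel to the smallest face of $\triangle$ containing $\mu$. The linear parts of the $f_{S_{i-1}}-f_{S_i}$ are sums of disjoint non-empty sets of these forms. It follows that the normals of the inequalities defining $\widetilde\triangle$ that are tight at $(\mu,f_{S_0}(\mu))$ are part of a lattice basis.

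Hence $\widetilde\triangle$ is non-singular once its vertices are made integral. So are its lower facets, which project isomorphically onto the $\triangle_S$. Counting tight inequalities shows that an $l$-face of $\Gamma$ whose interior lies in the interior of a $d$-face of $\triangle$ belongs to exactly $d-l+1$ subpolytopes. These are the conditions for a non-singular semi-stable partition in \cite[Section 3]{hu}.
\end{proof}

\section{Dual graphs of degenerations of toric varieties}

We begin with the necessary condition.

\begin{Thm}\label{necessary}
The dual graph of an admissible pair with rationally connected general fiber is collapsible.
\end{Thm}

\begin{proof}
We use induction on the dimension of the fiber. In dimension $0$ the dual graph is a point.

Since $X$ is klt, only finitely many exceptional divisors over $X$ have negative discrepancy. By \cite[Corollary 1.4.3]{bchm}, there is a projective birational morphism $g:X'\to X$, with $X'$ $\Q$-factorial, that extracts exactly those among them that dominate $C$. Put $D'=g^*D$, which is the strict transform of $D$. Then
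\[
K_{X'}+D'+E=g^*(K_X+D),\qquad E\ge0 .
\]
The support of $E$ is the whole exceptional locus, because $X$ is $\Q$-factorial. As $(X',D'+E)$ is log canonical, no log canonical center of $(X',D')$ lies in $E$. So these centers are strict transforms of strata of $D$. On the other hand, $D'_\tau=g^{-1}(D_\tau)$ is a union of log canonical centers, each of codimension at most $|\tau|$. It must therefore be the strict transform of $D_\tau$. Thus $(X',D')$ is admissible and has the same dual graph.

The general fiber of $X'$ is uniruled with canonical singularities, so $K_{X'}$ is not pseudo-effective over $C$. By \cite[Corollary 1.3.3]{bchm}, a minimal model program over $C$ ends with a Fano contraction onto a variety $W$. By Proposition \ref{mmp}, the dual graph collapses to that of $W$. The general fiber of $W$ is rationally connected of smaller dimension.
\end{proof}

\begin{Thm}\label{toric}
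For a compact polyhedron $\Pi$, the following are equivalent.
\begin{enumerate}
\item $\Pi$ is collapsible.
\item $\Pi$ is PL homeomorphic to $K_\Gamma$ for a non-singular semi-stable partition $\Gamma$ of a dilated standard simplex.
\item Every smooth projective variety of sufficiently large dimension has a semi-stable degeneration whose dual graph is PL homeomorphic to $\Pi$.
\item Some smooth projective toric variety has such a degeneration.
\end{enumerate}
\end{Thm}

\begin{proof}
Proposition \ref{cube} and Theorem \ref{partition} give $1\Rightarrow2$, and Hu's theorem gives $2\Rightarrow4$. Clearly $3\Rightarrow4$, and $4\Rightarrow1$ follows from Theorem \ref{necessary}.

For $1\Rightarrow3$, let $K$ be a chain triangulation of $\Pi$ with $N$ vertices, and let $X$ have dimension $n\ge2N-1$. Apply Theorem \ref{partition} with $|A|=n+1$ and at least two indices over each vertex. The toric variety $\mathcal P$ of $\widetilde\triangle$ is a semi-stable degeneration of $\CP^n$ with dual graph $K$.

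The facet over $\triangle_S$ has inner normal $y+\sum_{e\in S}m_e$. By Theorem \ref{partition}(1), the normals at any point are non-negative combinations of $y$ and the $\mu_a$ with $a\ne a_0$. So there is a toric morphism $\mathcal P\to\CP^n\times\C$. It maps $D_\tau$ onto the coordinate subspace spanned by those $a$ for which $S_a$ contains all members of $\tau$. This subspace has positive dimension.

Take a finite morphism $X\to\CP^n$, compose it with a general automorphism of $\CP^n$, and form $X\times_{\CP^n}\mathcal P$. By Kleiman's transversality theorem \cite{kleiman}, this space and all the $X\times_{\CP^n}D_\tau$ are smooth of the expected dimension. For $\tau\in K$, the image of $X\times D_\tau$ in $\CP^n\times\CP^n$ has dimension greater than $n$, so the preimage of the diagonal is non-empty and connected \cite{fh}. We have obtained a semi-stable degeneration of $X$ with dual graph $K$.
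\end{proof}

In statements 2 and 3, PL homeomorphism cannot be replaced by isomorphism with a given collapsible triangulation.

\begin{Thm}\label{limit}
Let $K$ have at least two vertices. Suppose that $K=K_\Gamma$ for a non-singular semi-stable partition of a compact polytope, or that $K$ is the dual graph of a semi-stable degeneration of Fano manifolds of Picard number one. Then some vertex of $K$ has contractible link.
\end{Thm}

\begin{proof}
In the first case we argue as for line shellings. The subpolytopes $\triangle_i$ are the domains of linearity of a function $\max f_i$ with $f_i$ affine \cite[Section 3]{hu}. Take a general interior point $\mu$, and let $j$ minimize $f_j(\mu)$. Along a ray from $\mu$ that meets $\triangle_j$, all the $f_j-f_i$ with $i\ne j$ are strictly increasing. So such a ray meets $\bigcup_{i\ne j}\triangle_j\cap\triangle_i$ exactly once. This union is thus homeomorphic to the set of directions from $\mu$ to $\triangle_j$, which is contractible. By the nerve theorem, the link of $j$ is contractible.

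In the second case, choose an ample $\Q$-divisor $\theta$ on the total space $X$ with $K_X+\theta\equiv\sum w_iD_i$. After perturbing $\theta$, the $w_i$ are distinct. Let $w_u$ be the largest. Run the minimal model program with scaling of $\theta$, which terminates by \cite{bchm}. At each step $K_X+\lambda\theta$ is nef and trivial on a ray $R$, with $\theta\cdot R>0$. Restriction to the general fiber gives $\lambda\ge1$. A nef divisor supported on a fiber is a multiple of that fiber, so $\lambda>1$ as long as two components remain. In that case
\[
\sum_i(w_u-w_i)\,D_i\cdot R=(\lambda-1)\,\theta\cdot R>0 .
\]
So $D_v\cdot R>0$ for some $v\ne u$. The step is birational and leaves the general fiber unchanged. By Proposition \ref{mmp}, it removes pairs $(\rho,\rho\cup\{v\})$ from the link of $u$. These are elementary collapses of the link, except that $\rho=\emptyset$ can occur once the link is the single point $v$. In the end one component remains, so all vertices of the link have been removed. Hence the link is collapsible.
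\end{proof}

\begin{Examp}\label{six}
Let $K$ have vertices $\infty$ and $i\in\Z/5$, and triangles $\{\infty,i,i+1\}$ and $\{i-1,i,i+1\}$. This is a standard example of a collapsible evasive complex. Collapsing the five free edges $\{i-1,i+1\}$ leaves a cone, so $K$ is collapsible. The link of $\infty$ is a pentagon, and the link of $i$ is a graph containing the cycle $\infty,i-1,i+1$. So $K$ is not of the form $K_\Gamma$, and it is not the dual graph of a semi-stable degeneration of any $\CP^n$.
\end{Examp}

\section{Semi-stable degenerations with a prescribed dual graph}

\begin{Thm}\label{exact}
A finite simplicial complex is isomorphic to the dual graph of a semi-stable degeneration with rationally connected general fiber if and only if it is collapsible.
\end{Thm}

One direction is Theorem \ref{necessary}. For the other, Subsection 5.1 sets up the induction, Subsection 5.2 proves two lemmas, and Subsection 5.3 reverses an elementary collapse.

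A \emph{model} will mean a smooth variety $X$, projective over the affine line with rationally connected general fiber, whose fiber over $0$ is reduced with simple normal crossings and connected strata $D_\tau$. It is a semi-stable degeneration over a neighborhood of $0$. A projective bundle over a model is a model with the same dual graph.

We will often use the following remark. Let $\cG$ be a vector bundle on $X$, and $L$ a line bundle on an open subset $U$. Then a section of $\cG\otimes L$ over $U$ becomes a global section for a suitable extension of $L$ to $X$. It suffices to extend $L$ in any way and add the divisor of poles.

\subsection{Charts}

Let $Y$ be a smooth affine variety with a torus action and a fixed point $o$. By \emph{coordinates} on $Y$ we mean homogeneous functions that vanish at $o$ and define an \'etale map to an affine space. To \emph{shrink} $Y$ is to invert an invariant function that is non-zero at $o$. This can remove any given invariant closed set not containing $o$. It never removes a point whose orbit closure contains $o$.

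\begin{Lemma}\label{shrink}
Each of the following holds after shrinking.
\begin{enumerate}
\item Let $\Omega\subset Y$ be an invariant open set with complement of codimension at least $2$, and let $\Omega\to U$ be a torsor under the torus. Then a given line bundle on $U$ is associated with a character, and its sections are the functions on $Y$ of that degree.
\item Suppose that, for some one-parameter subgroup, the coordinates $z$ of positive weight all have weight $1$. Then every function of weight $e>0$ lies in the ideal $(z)^e$. The same holds with the signs reversed.
\end{enumerate}
\end{Lemma}

\begin{proof}
1. The pullback to $\Omega$ extends to an equivariant line bundle on $Y$. Lift a generator of its fiber at $o$ to a homogeneous section, and remove the zeros of this section.

2. It is enough to treat finitely many homogeneous generators of $\cO(Y)$. Modulo any power of the maximal ideal of $o$, a function of weight $e$ is a polynomial of weight $e$ in the coordinates. By Krull's theorem it lies in $(z)^e\cO_{Y,o}$. The support of its class modulo $(z)^e$ is then an invariant closed set missing $o$.
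\end{proof}

Fix the vertex set $I$. Let $\Lambda$ be the lattice generated by $H$ and $\delta_i$ ($i\in I$), with the single relation $\sum\delta_i=0$. Let $T$ be the torus with character lattice $\Lambda$, and let $h:\Lambda\to\Z$ be the coefficient of $H$.

\begin{Def}\label{chart}
Let $X$ be a model whose dual graph $K$ has vertex set $I$. A \emph{chart of depth $c\ge2$} consists of a $T$-variety $(Y,o)$ as above, coordinates $(x,\xi,\eta)$ on $Y$, and an invariant open set $\Omega\subset Y$ that is a $T$-torsor over an open subset $U$ of $X$, such that:
\begin{enumerate}
\item $x_i$ has degree $\delta_i$ and is an equation on $\Omega$ for the pullback of $D_i$, and $h(\deg\xi_j)>0$ for all $j$;
\item $(x,\xi)$ identifies $V=\{\eta=0\}$ with an open subset of an affine space;
\item for each $x\in\C^I$ such that $\{i:x_i=0\}$ is a face of $K$, possibly empty, the set of $\xi$ with $(x,\xi)\in V\setminus\Omega$ has codimension at least $c$.
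\end{enumerate}
\end{Def}

A non-face has at least two elements, so $V\setminus\Omega$ has codimension at least $2$ in $V$. Hence no divisor through $o$ is disjoint from $\Omega$. After shrinking, $Y\setminus\Omega$ has codimension at least $2$, and we always assume this.

\begin{Lemma}\label{tree}
For every $c\geq2$, every tree is the dual graph of a model with a chart of depth $c$.
\end{Lemma}

\begin{proof}
Apply Theorem \ref{partition} to the tree, with $c$ indices over each vertex. Let $X=\Omega/T$ be the homogeneous coordinate presentation of the toric variety of $\widetilde\triangle$, and let $Y$ be the ambient affine space. Its coordinates are the $x_i$ for the lower facets and the $\xi_a$ for the facets $\mu_a=0$. We have $h(\deg\xi_a)=1$, and there is no $\eta$. Suppose that $\{i:x_i=0\}$ is a face. By Theorem \ref{partition}(2), the point $(x,\xi)$ lies in $\Omega$ unless all $c$ coordinates $\xi_a$ over some vertex vanish.
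\end{proof}

\subsection{Two lemmas}

Fix a $\CP^{s-1}$-bundle $Z\to F$, with $s\geq2$, over a smooth projective variety. Let $X$ be a smooth variety, projective over the affine line, that contains $Z$. The \emph{weight} of a line bundle on $X$ is its degree on a line in a fiber of $Z\to F$.

We call $X$ \emph{good} if it carries a $\Q$-divisor $P$ such that $P|_Z$ is the pullback of an ample class on $F$, and the augmented base locus $\Bp(P)$ is contained in $Z$. After passing to a multiple, $P$ is then the sum of an ample line bundle $A$ and a line bundle generated by global sections outside $Z$. It follows that
\begin{equation}\label{ample}
L\text{ has positive weight}\ \Longrightarrow\ L+kP\text{ is ample for }k\gg0 .
\end{equation}
Indeed, for large $k$ and then small $\epsilon>0$, the class $L+kP-\epsilon A$ is ample on $Z$ and positive on all curves not contained in $Z$. So it is nef.

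\begin{Lemma}\label{bundle}
Let $\ell$ be a section of a vector bundle $\cG$ on $X$ that vanishes on $Z$. Let $\partial:\bigoplus N_j\to\cG$ be a surjection, where the $N_j$ are line bundles of negative weight. In the bundle of lines $\p(\cO\oplus\bigoplus N_j)$, put
\[
X'=\{[u:y] : u\ell=\partial y\}.
\]
This is a projective bundle over $X$, and $Z$ lifts to it as $[1:0]$. It is good in each of the following cases:
\begin{enumerate}
\item $X$ is good;
\item $\ell$ vanishes only on $Z$, the map $Z\to F$ extends to $X$, and the $N_j$ differ from each other by pullbacks from $F$.
\end{enumerate}
\end{Lemma}

\begin{proof}
There is a $\Q$-divisor $P$ on $X$ with the required restriction to $Z$, such that all $P-N_j$ are ample. In case 1, take a multiple of the given one and use \eqref{ample}. In case 2, add to $N_1$ an ample $\Q$-divisor of the opposite weight and the pullback of a sufficiently ample class on $F$.

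Put $P'=\cO(1)+P$. It agrees with $P$ on $Z$, since $u\ne0$ there. It is the sum of the relatively ample divisor $\{y_j=0\}$ and the pullback of the ample class $P-N_j$. Hence $\Bp(P')\subset\{y=0\}$. In case 2 this set is $Z$. In case 1, writing $P'=\{u=0\}+P$ shows in the same way that $\Bp(P')$ lies in the union of $\{u=0\}$ and the preimage of $Z$. This union meets $\{y=0\}$ in $Z$.
\end{proof}

The case $\cG=0$ is allowed. We describe $X'$ by its open subset $u=1$, and say that we \emph{adjoin variables $y$ with $\ell=\partial y$}.

\begin{Lemma}\label{generate}
Let $X$ be good, with $P$ as in \eqref{ample}. Suppose that, in a neighborhood of $Z$, the subvariety $Z$ is the transverse zero locus of sections $n_j$ of line bundles. Then for any line bundle $L$ and $k\gg0$, the bundle $L+kP$ is generated by global sections outside $Z$. If $L$ has weight $0$, it is generated everywhere.
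\end{Lemma}

\begin{proof}
The first claim follows from the decomposition of $P$. For the second, extend the $n_j$ to $X$ and put $\Delta=\sum\operatorname{div}n_j$. The pair $(X,\Delta)$ has simple normal crossings near $Z$. So $Z$ is a log canonical center disjoint from the non-log-canonical locus. For such a center, the vanishing theorem of Ambro and Fujino \cite[Theorem 8.1]{fujino} says that $H^0(X,M)\to H^0(Z,M)$ is onto whenever $M-(K_X+\Delta)$ is ample. By adjunction $K_X+\Delta$ has weight $-s$. So by \eqref{ample} this applies to $M=L+kP$. For large $k$, the restriction $M|_Z$ is the pullback of a very ample bundle on $F$.
\end{proof}

\subsection{Reversing an elementary collapse}

\begin{Prop}\label{step}
Let $K'$ collapse to $K$ by removing $\sigma$ and $\sigma\cup\{v\}$, where $s=|\sigma|\ge2$. Let $c'\ge2$ and $c>(s+1)(c'-1)+s-1$. If $K$ is the dual graph of a model $X$ with a chart of depth $c$, then $K'$ is the dual graph of a model with a chart of depth $c'$.
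\end{Prop}

A collapsible complex is obtained from a spanning tree by finitely many such steps. So this proposition, together with Lemma \ref{tree} for large $c$, proves Theorem \ref{exact}.

\begin{proof}
Put $J=I\setminus(\sigma\cup\{v\})$, $\Lambda'=\Lambda\oplus\Z$ and $T'=T\times\C^*$. The last component of a degree in $\Lambda'$ is called its weight. We extend $h$ by zero on the summand $\Z$. Adjoined variables always get the degrees that make their equations homogeneous.

\medskip\noindent
{\bf Step 1: The variety $Z$.}
Let $E$ be the affine space with coordinates
\[
f^{(v)}\in\C^{c'},\qquad f^{(i)}\in\C^{c'},\qquad z_i\in\C\qquad(i\in\sigma),
\]
of degrees $(H,0)$, $(H+\delta_i,0)$ and $(\delta_i,1)$. These degrees generate a lattice $\Lambda''$, with torus $T''$, and $\Lambda'=\Lambda''\oplus\bigoplus_{l\in J}\Z\delta_l$. Let $E^\circ$ be the set where the vector $z$ and the $s+1$ vectors $f^{(i)}$, $i\in\sigma\cup\{v\}$, are all non-zero. Then $Z=E^\circ/T''$ is a $\CP^{s-1}$-bundle over $F=(\CP^{c'-1})^{s+1}$. We have $\operatorname{Pic}Z=\Lambda''$ and $\dim Z<c$, and the two meanings of weight agree.

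Choose an ample $\gamma\in\Lambda''$ with $h(\gamma)>0$, and a large integer $k_0$. Define $\iota:\Lambda\to\Lambda'$ by
\[
\delta_i\mapsto(\delta_i,1)\ \ (i\in\sigma),\quad \delta_v\mapsto(\delta_v,-s),\quad \delta_l\mapsto(\delta_l,0)\ \ (l\in J),\quad H\mapsto k_0\Big(\gamma+\sum_{l\in J}\delta_l\Big).
\]
Let $T'$ act on $Y$ through $\iota$. Since $h(\deg\xi_j)>0$, we have $\iota(\deg\xi_j)=\gamma_j+\sum_l b_{jl}\delta_l$, with $\gamma_j$ very ample on $Z$, $h(\gamma_j)>0$ and $b_{jl}>0$. Take a general polynomial $\psi_j(f,z)$ of degree $\gamma_j$, and put $\varphi_j=\psi_j\prod_l x_l^{b_{jl}}$. Write $n$ for any one of the functions
\begin{equation}\label{normal}
\eta_k,\qquad \xi_j-\varphi_j,\qquad x_i-z_i\quad(i\in\sigma)
\end{equation}
on $Y_0=Y\times E$. Together with $f,z,x_J,x_v$, they are coordinates on $Y_0$.

Let $\widehat Z\cong E\times\C^J$ be the common zero locus of $x_v$ and all the $n$. Each of its points has the origin in its orbit closure, so it survives all shrinking. Its open subset $\widehat Z^\circ=E^\circ\times(\C^*)^J$ has quotient $Z$ by $T'$.

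At a point of $\widehat Z^\circ$, the set $\{i:x_i=0\}$ consists of $v$ and a proper subset of $\sigma$, so it is a face of $K$. The value of $\varphi$ at this point is a surjective linear function of $\psi$. By Definition \ref{chart}(3), the $\psi$ for which the point fails to lie in $\Omega_0=\Omega\times E^\circ$ have codimension at least $c$. Since $c>\dim Z$, a general $\psi$ gives $\widehat Z^\circ\subset\Omega_0$.

The homomorphism $T'\to T\times T''$ is injective. So $\Omega_0/T'$ is a torsor over $U\times Z$ under the quotient torus, that is, a fiber product of punctured line bundles. Extend these line bundles to $X\times Z$, and let $X_0$ be the fiber product of their completions to $\CP^1$-bundles. This is a model with dual graph $K$. It maps to $F$, and it contains $Z=\widehat Z^\circ/T'$.

\medskip\noindent
{\bf Step 2: A good model.}
Choose sections $\ell_k$ of an ample line bundle on $X_0$, of weight $d$, whose common zero set is $Z$. Adjoin variables $w$ of weight $-1$ with
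\[
\ell_k=\sum_{|\beta|=d+1}z^\beta w_{k\beta}.
\]
The $z_i$ have no common zero on $X_0$, and their degrees differ by classes from $F$. By Lemma \ref{bundle}(2), the resulting model $X_1$ is good. By Lemma \ref{shrink}(1), we may regard the $\ell_k$ as functions of weight $d$ on $Y_0$. They vanish on $\widehat Z$.

\medskip\noindent
{\bf Step 3: Splitting the normal bundle.}
For each $n$ in \eqref{normal} of weight $d_n\ge0$, adjoin variables $y$ of weight $-1$ with
\begin{equation}\label{subst}
n=\sum_{|\alpha|=d_n+1}z^\alpha y_{n\alpha}.
\end{equation}
This substitution is in the spirit of a N\'eron blow-up. The same equations define a smooth affine variety $Y_1$ over $Y_0$. Its coordinates are $z$, of weight $1$; $f$ and $x_J$, of weight $0$; and $x_v$, the $y$ and the remaining $n$, of negative weight. The coordinates of negative weight generate the ideal of $\widehat Z$ in $Y_1$. So $\ell_k$ is a combination of them, with coefficients of weight at least $d+1$. By Lemma \ref{shrink}(2),
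\[
\ell_k=\sum_{|\beta|=d+1}z^\beta\ell_{k\beta}
\]
for homogeneous functions $\ell_{k\beta}$ of weight $-1$ on $Y_1$.

Thus $(w_{k\beta}-\ell_{k\beta})_\beta$ is a section of the kernel bundle of the row $(z^\beta)_\beta$, and it vanishes on $Z$. The linear syzygies of the monomials $z^\beta$ give a surjection $\partial$ onto this bundle. Adjoin variables $w'$ of weight $-2$ with
\[
(w_{k\beta}-\ell_{k\beta})_\beta=\partial w'_k .
\]
Finally adjoin two free variables $a,b$, of degrees $(0,-1)$ and $(\delta_v,-1)$.

By Lemma \ref{bundle}(1), these three operations turn $X_1$ into a good model $X_2$ with dual graph $K$. The last equations eliminate $w$. So let $Y_2$ be the product of $Y_1$ with the affine space of $(w',a,b)$, and let $\Omega_2$ be the preimage of $\Omega_0$. Then $\Omega_2/T'$ is an open neighborhood of $Z$ in $X_2$, in which $Z$ is the transverse zero locus of the coordinates of negative weight. The map $Y_2\to Y_0$ is smooth where $z\ne0$, so $Y_2\setminus\Omega_2$ has codimension at least $2$.

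The fixed locus of $\C^*$ in $Y_2$ is the affine space $\Phi\subset\widehat Z$ with coordinates $(f,x_J)$. Let $\Phi^\circ$ be the set where all $f^{(i)}$ and all $x_l$, $l\in J$, are non-zero.

\medskip\noindent
{\bf Step 4: A complete intersection.}
Let $r_1,\dots,r_m$ be the coordinates on $Y_2$ of weight at most $-2$ other than $x_v$, and put
\[
r_0=x_v-a^{s-1}b .
\]
Extend $r_j$ to a section of a line bundle $R_j$ on $X_2$, of weight $-e_j\le-2$. Extend the coordinates of weight $-1$ likewise. Fix a line bundle $N_0$ of weight $-1$, and put $N=N_0-kP$ with $k\gg0$. By Lemma \ref{shrink}(1), we regard sections of all these bundles as functions on $Y_2$. Put
\[
\Sigma=\{z=0,\ x_v=0,\ (f,x_J)\in\Phi^\circ\}\subset Y_2 .
\]
We claim:
\begin{itemize}
\item[(i)] The sections of $R_j-e_jN$ have no common zero on $X_2$ or on $\Sigma$.
\item[(ii)] The sections of $R_j-N$ have no common zero on $X_2\setminus Z$, nor at a point of $\Sigma$ where some coordinate of weight $-1$ is non-zero.
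\end{itemize}
On $X_2$ both follow from Lemma \ref{generate}. By Lemma \ref{shrink}(2), all functions of positive weight vanish on $\Sigma$. So the $\C^*$-orbit of a point of $\Sigma$ has a limit in $\Phi^\circ$. This limit is also the limit of an orbit in $\widehat Z^\circ$. Hence the sections of a globally generated bundle of weight $0$ have no common zero on $\Sigma$, which gives (i). For (ii), multiply the $(e_j-1)$-th power of the non-zero coordinate by sections of the complementary bundle. That bundle has weight $0$, and is globally generated for large $k$.

Now take $M\gg0$. Define $X^-\subset\p(\cO\oplus N^{\oplus M})$, with fiber coordinates $[u:\zeta]$, by
\begin{equation}\label{ci}
r_ju^{e_j}+u^{e_j-1}\sum_{\nu=1}^Mg_{j\nu}\zeta_\nu+G_j(\zeta)=0\qquad(0\le j\le m).
\end{equation}
Here the $g_{j\nu}$ are general sections of $R_j-N$, and $G_j$ is a general form of degree $e_j$ with coefficients in $H^0(R_j-e_jN)$. Let $Y^-\subset Y_2\times\C^M$ be given by the same equations with $u=1$. Both $Z$ and $\widehat Z$ lift by $\zeta=0$.

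Consider the equations \eqref{ci} over $X_2$, over any stratum of its central fiber, or over $\Sigma$. Where $\zeta\ne0$, they are transverse by (i) and Bertini's theorem. Matrices of size $(m+1)\times M$ and non-maximal rank have codimension $M-m$. So for large $M$ the matrix $(g_{j\nu})$ has rank $m+1$ at every point listed in (ii). Over these points the equations are therefore transverse along $\zeta=0$ as well. Along $\widehat Z$ the $g_{j\nu}$ vanish, since they have negative weight, and the differentials of the equations are the $dr_j$. This has three consequences.
\begin{itemize}
\item[(a)] $X^-$ is smooth. After shrinking, $Y^-$ has as coordinates $z$, $f$, $x_J$ and the variables of weight $-1$, including $a,b,\zeta$. We denote the variables of weight $-1$ collectively by $\mathbf y$. We have $\widehat Z=\{\mathbf y=0\}$.
\item[(b)] Outside $Z$, the pullbacks $D_i^-$ of the $D_i$ are smooth and meet transversely.
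\item[(c)] The function $x_v$ cuts out a smooth divisor in $\{z=0,\ \mathbf y\ne0,\ (f,x_J)\in\Phi^\circ\}\subset Y^-$.
\end{itemize}

For $\tau\in K$, including $\tau=\emptyset$, the set $D_\tau^-\setminus Z$ is non-empty and connected. Indeed, its subset $\{u=0\}$ is proper and surjective over the corresponding stratum of $X_2$. The fibers are intersections of $m+1$ hypersurfaces in $\CP^{M-1}$, so this subset is connected. Every irreducible component of $D_\tau^-$ has positive-dimensional fibers, so it meets $\{u=0\}$.

For $M\ge\sum e_j$, the general fiber of $X^-\to X_2$ is a smooth Fano complete intersection, hence rationally connected. By \cite{ghs}, the general fiber of $X^-$ over the affine line is rationally connected.

\medskip\noindent
{\bf Step 5: The flip.}
The variety $X^-$ is good, as a subvariety containing $Z$ of the good variety $\p(\cO\oplus N^{\oplus M})$. By (a) and Lemma \ref{generate}, its divisor $P$ is semi-ample. It defines a birational contraction $\pi:X^-\to\overline X$ onto a normal variety, projective over the affine line, that contracts exactly the fibers of $Z\to F$. By the same lemma, line bundles of weight $0$ descend to $\overline X$.

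We construct the flip of $\pi$ as a variation of quotients by $\C^*$, as in \cite{thaddeus}. By Lemma \ref{shrink}(2), we may assume that on $Y^-$ the functions of positive weight lie in $(z)$, and those of negative weight lie in $(\mathbf y)$. Then the two maps
\[
\{z\ne0\}/\C^*\ \longrightarrow\ \overline Y=Y^-/\!/\C^*\ \longleftarrow\ \{\mathbf y\ne0\}/\C^*
\]
are the $\operatorname{Proj}$ of the non-negative and of the non-positive part of $\cO(Y^-)$. They are isomorphisms away from $\Phi$. Over $\Phi$ they are projective space bundles, with homogeneous coordinates $z$ and $\mathbf y$ respectively. Both sources are smooth, since $\C^*$ acts freely where a coordinate of weight $\pm1$ is non-zero.

Let $\Omega^-\subset Y^-$ be the preimage of $\Omega_0$, with $\widehat Z\setminus\widehat Z^\circ$ removed. Then $U^-=\Omega^-/T'$ is a neighborhood of $Z$ in $X^-$. Also $\Omega^-/\C^*$ is the full preimage of an open set $\overline Y^\circ\subset\overline Y$ with $\overline Y^\circ\cap\Phi=\Phi^\circ$. The $T$-torsor $\Omega^-/\C^*\to U^-$ is given by line bundles of weight $0$, so it descends to a torsor over $\pi(U^-)$. This torsor is $\overline Y^\circ$, because both are normal contractions of $\Omega^-/\C^*$ with the same fibers.

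Let $L$ extend the line bundle of degree $(0,-1)$, and put
\[
X^+=\operatorname{Proj}_{\overline X}\bigoplus_{e\ge0}\pi_*L^e .
\]
The pullback of this algebra to $\overline Y^\circ$ is the non-positive part of $\cO(Y^-)$. So the algebra is finitely generated, and $X^+$ is smooth and projective over the affine line. Its part over $\pi(U^-)$ is $\Omega^+/T'$, where $\Omega^+$ is the set of points over $\overline Y^\circ$ with $\mathbf y\ne0$. The locus $Z^+=\{z=0\}$ in this part is a projective space bundle over $F$, and
\[
X^+\setminus Z^+=X^-\setminus Z .
\]

Let $D_i^+$ be the transform of $D_i^-$. Its equation on $\Omega^+$ is $x_i$. For $i\in\sigma$, equation \eqref{subst} gives $x_i\equiv z_i$ modulo $(z)^2$. So near $Z^+$ these $s$ divisors are smooth and meet transversely in $Z^+$. They have no other common point, since $\sigma\notin K$. For $l\in J$, the divisor $D_l^+$ misses $Z^+$. By (c), $D_v^+$ meets $Z^+$ transversely. This intersection is non-empty and connected, because it is given in each fiber of $Z^+\to F$ by a form of degree $s$ in $\mathbf y$.

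Together with (b), this shows that the central fiber of $X^+$ is reduced with simple normal crossings. For $\tau\not\supset\sigma$, the set $D_\tau^-\setminus Z$ is dense in $D_\tau^+$. So all strata are connected, and the only new faces are $\sigma$ and $\sigma\cup\{v\}$. Thus $X^+$ is a model with dual graph $K'$.

\medskip\noindent
{\bf Step 6: The new chart.}
Let $Y'=\{a=1\}\subset Y^-$ and $\Omega'=Y'\cap\Omega^+$. Since $a$ has degree $(0,-1)$, the set $\Omega'$ is a $T$-torsor over an open subset of $X^+$. Let $\xi'$ consist of $f$ and of the variables $y_{n\alpha}$ with $n=\xi_j-\varphi_j$. The function $h$ is positive on their degrees. Let $\eta'$ consist of all the other variables in $\mathbf y$, except $a$ and $b$.

On $\{\eta'=0\}\subset Y^-$ we have $\zeta=0$, so all $r_j$ vanish by \eqref{ci}. With \eqref{subst}, this gives
\begin{equation}\label{last}
\eta=0,\quad w'=0,\quad x_i=z_i\ \ (i\in\sigma),\quad x_v=a^{s-1}b,\quad \xi_j=\varphi_j+\sum_\alpha z^\alpha y_{n\alpha}.
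\end{equation}
By Definition \ref{chart}(2) for $Y$, the locus $\{\eta'=0\}$ is therefore an invariant open neighborhood of the origin in the affine space of $(z,x_J,a,b,\xi')$. Its slice $V'$ at $a=1$ is an open subset of the affine space of $(x,\xi')$. It contains the point $o'$ with $x=0$ and $\xi'=0$, which is fixed by $T$. After shrinking $Y'$ about $o'$, the functions $(x,\xi',\eta')$ are coordinates. Conditions 1 and 2 of Definition \ref{chart} hold.

For condition 3, fix $x$ whose zero set $\tau$ is a face of $K'$. Outside a set of codimension $c'$, all $f^{(i)}$ are non-zero, and we assume this. If $\tau\supset\sigma$, then $z=0$ and $\tau\cap J=\emptyset$. So the point lies over $\Phi^\circ$, and it is in $\Omega'$. If $\tau\not\supset\sigma$, then $\tau\in K$ and $z\ne0$. The point is then in $\Omega'$ as soon as its image $(x,\xi)\in V$ is in $\Omega$. By \eqref{last}, $\xi$ is a surjective affine function of the $y_{n\alpha}$ for fixed $f$. So this fails only in codimension at least $c\ge c'$.
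\end{proof}

\section{Some remaining questions}

The dimensions in Theorems \ref{toric} and \ref{exact} depend on the size of the complex. We do not determine the dual graphs that occur in a fixed dimension.

Theorem \ref{limit} shows that the general fiber in Theorem \ref{exact} cannot always be a projective space, and that the degeneration cannot always come from a partition. It says nothing about non-toric degenerations of toric varieties of higher Picard number. We do not know whether these realize every collapsible complex up to isomorphism.

\begin{thebibliography}{99}
\bibitem{af} K.~Adiprasito, L.~Funar: \emph{CAT(0) metrics on contractible manifolds}, arXiv:1512.06403.
\bibitem{aos} F.~Ardila, M.~Owen, S.~Sullivant: \emph{Geodesics in CAT(0) cubical complexes}, Adv. in Appl. Math. 48 (2012), 142--163.
\bibitem{bchm} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan: \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.
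\bibitem{cfs} A.~Chen, F.~Frick, A.~Shiu: \emph{Neural codes, decidability, and a new local obstruction to convexity}, SIAM J. Appl. Algebra Geom. 3 (2019), 44--66.
\bibitem{dfkx} T.~de Fernex, J.~Koll\'ar, C.~Xu: \emph{The dual complex of singularities}, Adv. Stud. Pure Math. 74 (2017), 103--129; arXiv:1212.1675.
\bibitem{fujino} O.~Fujino: \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. 47 (2011), 727--789.
\bibitem{fh} W.~Fulton, J.~Hansen: \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. 110 (1979), 159--166.
\bibitem{ghs} T.~Graber, J.~Harris, J.~Starr: \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.
\bibitem{hx} A.~Hogadi, C.~Xu: \emph{Degenerations of rationally connected varieties}, Trans. Amer. Math. Soc. 361 (2009), 3931--3949.
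\bibitem{hu} S.~Hu: \emph{Semi-stable degeneration of toric varieties and their hypersurfaces}, arXiv:math/0110091.
\bibitem{jn} R.~A.~Jeffs, I.~Novik: \emph{Convex union representability and convex codes}, arXiv:1808.03992.
\bibitem{kleiman} S.~Kleiman: \emph{The transversality of a general translate}, Compositio Math. 28 (1974), 287--297.
\bibitem{kollar} J.~Koll\'ar: \emph{Simple normal crossing varieties with prescribed dual complex}, arXiv:1301.1089.
\bibitem{loginov} K.~Loginov: \emph{On semistable degenerations of Fano varieties}, arXiv:1909.08319.
\bibitem{soukhanov} L.~Soukhanov: \emph{A surface degeneration with non-collapsible contractible dual complex}, arXiv:2012.10995.
\bibitem{thaddeus} M.~Thaddeus: \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996), 691--723.
\bibitem{vdv} M.~van de Vel: \emph{Collapsible polyhedra and median spaces}, Proc. Amer. Math. Soc. 126 (1998), 2811--2818.
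\end{thebibliography}

\end{document}
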